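\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\Rbb}{\mathbb R}
\newcommand{\Tbb}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\K}{\mathcal K}
\newcommand{\tE}{\tilde E}
\newcommand{\dd}{\mathfrak d}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Topological inflation and cosmic no-hair]{Topological inflation and cosmic no-hair for the Einstein--nonlinear scalar field equations}
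\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Einstein equations coupled to finitely many scalar fields,
\[
\Ric(g)=d\phi\cdot d\phi+V(\phi)g,\qquad \Box_g\phi=\nabla V(\phi),
\]
for a positive confining potential that may have maxima, saddles and degenerate critical points. Assume that $\Hess V>-\frac43V$ at the critical points. We prove that expanding data of sufficiently long wavelength, on any closed orientable three-manifold, have future geodesically complete developments in which every observer sees de Sitter space at late times. No symmetry is assumed and the field may have large amplitude. The limiting cosmological constant depends on the observer. If the data contain a topological defect, then its core stays in a false vacuum forever and fills an exponentially growing volume. For positive potentials, this proves the topological inflation scenario of Linde and Vilenkin for the full nonlinear system, and it extends future completeness from the nondegenerate minima treated by Ringstr\"om to unstable critical points. The constant $\frac43$ is optimal for our gradient estimate. The proof adapts the solution-dependent time and the zoom-in variables introduced by C.~Liu for the nonlinear Jeans-type instability.

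\vspace{2mm}
\noindent{\bf Keywords:} Einstein--scalar field equations, cosmic no-hair, topological inflation, Fuchsian systems

\vspace{2mm}
\noindent{\bf Mathematics Subject Classification:} Primary 35Q76; Secondary 35B40, 83C05, 83F05
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed, connected, orientable three-manifold. Let $\mathcal T$ be the quotient of $\Rbb^m$ by a discrete subgroup, which may be trivial, and let $V\in C^\infty(\mathcal T)$. In units with $8\pi G=1$, we consider the system
\begin{equation}\tag{Eq.1}\label{Eq1}
\Ric_{\alpha\beta}=\partial_\alpha\phi\cdot\partial_\beta\phi+V(\phi)g_{\alpha\beta},\qquad \Box_g\phi=\nabla V(\phi)
\end{equation}
for a Lorentzian metric $g$ and a $\mathcal T$-valued field $\phi$. Initial data consist of a Riemannian metric $\gamma$ on $\Sigma$, a second fundamental form $k$, the field $\phi$ and its normal derivative $\pi$. They are smooth and satisfy the constraints
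\begin{equation}\tag{Eq.2}\label{Eq2}
\bar R+\theta^2-|k|^2=|\pi|^2+|\bar\nabla\phi|^2+2V(\phi),\qquad \bar\nabla^ak_{ab}-\bar\nabla_b\theta=\pi\cdot\bar\nabla_b\phi .
\end{equation}
Here $\theta=\tr k$, bars refer to the spatial metric, and $\theta>0$ means expansion.

\begin{remark}[Main goals]
We want to determine the future of solutions whose field does not settle in one minimum of $V$. For a large class of potentials and data we show that
\begin{enumerate}
\item (Completeness) no singularity forms;
\item (Cosmic no-hair) the region visible to any observer approaches de Sitter space;
\item (Topological inflation) at the core of a defect, the limit is the de Sitter space of a \emph{higher} critical value of $V$.
\end{enumerate}
\end{remark}

\begin{remark}[Motivations]
In 1994, Linde \cite{Linde} and Vilenkin \cite{Vilenkin} argued as follows. A field that rolls off a maximum of $V$ in different directions at different places must stay near the maximum somewhere in between. If the maximum is flat enough, then this region expands faster than it is eroded, and inflation never ends there. The evidence has been heuristic, or numerical in symmetry classes \cite{SSTM}. On the mathematical side, Ringstr\"om \cite{Ringstrom08} proved future completeness and de Sitter asymptotics near a positive \emph{nondegenerate minimum}. To the best of our knowledge, there has been no such theorem without symmetry near a maximum or a saddle.
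\end{remark}

\begin{remark}[Not a stability problem]
The solutions we construct stay close to no homogeneous solution. Points near a defect linger at the maximum for arbitrarily long times before they fall. The limiting Hubble rate is therefore a discontinuous function on $\Sigma$, and the comoving gradient of $\phi$ is unbounded.
\end{remark}

\subsection{Reference ODEs}\label{s:ref}
Suppose $V>0$, and put
\[
h(\phi):=\sqrt{V(\phi)/3},\qquad Z:=(\phi,\pi,k),
\]
where $k$ is now a symmetric $3\times3$ matrix, $\theta=\tr k$ and $\sigma:=k-\frac13\theta I$. Drop all spatial derivatives in \eqref{Eq1}, and replace proper time $T$ by $s$, where $ds=h\,dT$. This gives the \emph{reference ODE}
\begin{equation}\label{e:ode}
\partial_sZ=F(Z):=h^{-1}\bigl(\pi,\ -\theta\pi-\nabla V,\ VI-\theta k\bigr).
\end{equation}
The first constraint becomes $r(Z)=0$, where
\begin{equation}\label{e:r}
r(Z):=|\pi|^2+2V+|k|^2-\theta^2,\qquad\text{that is,}\qquad \tfrac13\theta^2=V+\tfrac12\bigl(|\sigma|^2+|\pi|^2-r\bigr).
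\end{equation}
Each critical point $\phi_*$ of $V$ gives an equilibrium $(\phi_*,0,h(\phi_*)I)$, which represents de Sitter space. The linearization there is
\[
\partial_s\dot\phi=h^{-1}\dot\pi,\qquad \partial_s\dot\pi=-3\dot\pi-h^{-1}(\Hess V)\dot\phi,\qquad \partial_s\dot k=-3\dot k-(\tr\dot k)I .
\]
Its eigenvalues are $-3$, $-6$ and the roots $z$ of
\begin{equation}\label{e:roots}
z^2+3z+3b/V(\phi_*)=0,\qquad b\in\operatorname{spec}\Hess V(\phi_*).
\end{equation}

\subsection{Main theorems}\label{s:main}
We make two \textbf{assumptions}.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $V>0$, and all sublevel sets of $V$ are compact.
\item\label{A2} $\Hess V>-\frac43VI$ at every critical point of $V$.
\end{enumerate}
For $\Theta>0$ define the compact set
\[
\K:=\{Z:\ V(\phi)\le\Theta^2,\ |\pi|^2+|k|^2\le2\Theta^2\}.
\]
Let $\mu_*$ be the maximum of $0$ and the real parts of the roots \eqref{e:roots}, taken over all critical points with $V\le\Theta^2$. By \ref{A1}, \ref{A2} and compactness, $\mu_*<1$.

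Since $\Sigma$ is parallelizable, we may fix a global frame $X_1,X_2,X_3$. Norms and distances on $\Sigma$ are defined by this frame.

\begin{definition}[Long-wavelength data]\label{d:data}
Let $0<\ep\le1$. Consider data satisfying \eqref{Eq2}, together with a $\gamma$-orthonormal frame $e_a=E_a^iX_i$. They belong to $\mathcal D(\ep;\Theta,M,N)$ if $0<\theta\le\Theta$ and
\[
\|\ep^{-1}E\|_{H^{N+1}}+\|\ep E^{-1}\|_{L^\infty}+\|(k_{ab},\pi,X\phi)\|_{H^N}\le M .
\]
\end{definition}
Thus the data vary on the physical scale $\ep^{-1}$. Neither the oscillation of $\phi$ nor the shear has to be small. Examples are given in Appendix \ref{s:data}.

We label the geodesics normal to the initial slice by $x\in\Sigma$. Let $T$ be proper time along them, $e_0$ their unit tangent, and $e_a$ the parallel transport of the initial frame. The time function that we use is defined by
\begin{equation}\label{e:clock}
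e_0s=h(\phi),\qquad s|_{T=0}=0 .
\end{equation}
In the coordinates $(s,x)$ we write
\begin{equation}\label{e:frame}
e_0=h\partial_s,\qquad e_a=E_a^iX_i+w_a\partial_s,
\end{equation}
and we set
\[
k_{ab}=g(\nabla_{e_a}e_0,e_b),\qquad \Gamma_{abc}=g(\nabla_{e_a}e_b,e_c),\qquad \pi=e_0\phi,\qquad\psi_a=e_a\phi .
\]

\begin{theorem}[Completeness and cosmic no-hair]\label{t:main}
Assume \ref{A1} and \ref{A2}. Let $\Theta>0$, $\mu\in(\mu_*,1)$ and $\delta:=1-\mu$. There is an integer $N$, and for every $M$ there are $\ep_0,C>0$, such that the following holds for all $\ep\le\ep_0$ and all data in $\mathcal D(\ep;\Theta,M,N)$.
\begin{enumerate}[leftmargin=*]
\item The future of the data in the maximal globally hyperbolic development is $[0,\infty)\times\Sigma$ in the coordinates $(s,x)$. It is future causally geodesically complete.
\item We have $Z\in\K$ and
\begin{gather}
|XZ|\le Ce^{\mu s},\qquad |E|\le C\ep e^{-s},\qquad |E^{-1}|\le C\ep^{-1}e^{s},\label{e:est1}\\
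|\Gamma|+|\psi|+|w|+|\partial_sZ-F(Z)|\le C\ep e^{-\delta s}.\label{e:est2}
\end{gather}
\item For every $x\in\Sigma$ there is $H(x)>0$ such that, at $x$ and as $s\to\infty$,
\[
k\to H(x)I,\qquad \pi\to0,\qquad \nabla V(\phi)\to0,\qquad V(\phi)\to3H(x)^2 .
\]
In particular $3H(x)^2$ is a critical value of $V$.
\item Every future inextendible causal curve $\mathfrak c$ has a limiting position $x_{\mathfrak c}\in\Sigma$. As $S\to\infty$, uniformly on $J^-(\mathfrak c)\cap\{s\ge S\}$, the frame components of $d\phi$ tend to zero, and those of the Riemann tensor tend to their values for constant curvature $H(x_{\mathfrak c})^2$.
\item For $x\in\Sigma$, $s\geq0$ and $0<\rho\le1$, the set $\{y:|Z(s,y)-Z(s,x)|\le\rho\}$ has volume at least $C^{-1}(\rho\,\ep^{-1}e^{\delta s})^3$ in the metric induced on the slice.
\end{enumerate}
\end{theorem}

\begin{theorem}[Topological inflation]\label{t:top}
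\leavevmode
\begin{enumerate}[leftmargin=*]
\item In the setting of Theorem \ref{t:main}, let $c\in\Rbb$ and $\kappa>0$, and let $\iota:B\to\Sigma$ be a continuous map from a closed ball of positive dimension. Suppose that initially $\frac13\theta^2\le c-\kappa$ on $\iota(\partial B)$, and that $\phi\circ\iota|_{\partial B}$ is not null-homotopic as a map into $\{V<c\}$. If $\ep$ is sufficiently small, depending also on $\kappa$, then $3H^2<c$ on $\iota(\partial B)$, while $3H(x)^2\ge c$ for some $x\in\iota(B)$.
\item Let $\Sigma=\Tbb^3$ and $\mathcal T=\Rbb^m$ with $m\in\{1,2,3\}$. Let
\begin{equation}\label{e:hat}
V=V_1+\tfrac a4(|\phi|^2-\upsilon^2)^2,\qquad V_1,a,\upsilon>0,\qquad a\upsilon^2<\tfrac43V(0).
\end{equation}
There are nonempty open sets of data, with $|\phi|+|\pi|+|k-h(0)I|+|\psi|+|\Gamma|$ as small as we wish, whose developments satisfy Theorem \ref{t:main} and have the following property. The set
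\[
\mathcal W:=\{x:\ \phi(s,x)\to0\}
\]
is closed and nonempty, its complement is nonempty, and $|\phi|\to\upsilon$ at every point of the complement. For $m=1$, the set $\mathcal W$ separates two nonempty open sets on which $\phi\to\upsilon$ and $\phi\to-\upsilon$, respectively.
\end{enumerate}
\end{theorem}

Here ``open'' refers to the norm of Definition \ref{d:data}, among solutions of \eqref{Eq2}. The cases $m=1,2,3$ are domain walls, strings and monopoles. By Theorem \ref{t:main}(5), applied at a point of $\mathcal W$, the false vacuum eventually fills a volume of order at least $e^{3\delta s}$.

\begin{theorem}[Optimality of the constant $\frac43$]\label{t:sharp}
Assume \ref{A1}, and suppose that \ref{A2} fails. Then there is a family of data on $\Tbb^3$, indexed by $\ep\in(0,1]$, which lies in $\mathcal D(\ep;\Theta,M_N,N)$ for every $N$, with $\Theta$ and $M_N$ independent of $\ep$, and has the following property. For each $S>0$ the solution exists on $[0,S]\times\Tbb^3$ when $\ep$ is small, and
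\[
\liminf_{\ep\to0}\ \ep^{-1}\|\psi(S)\|_{L^\infty}\ge\tfrac12 .
\]
Hence \eqref{e:est2} is false for every choice of $C,\delta>0$.
\end{theorem}

\begin{corollary}[Unstable de Sitter spaces]\label{c:dS}
Assume \ref{A1} and \ref{A2}, and let $\phi_*$ be any critical point of $V$. Consider the de Sitter data $(h(\phi_*)^{-2}g_{\mathbb S^3},0,\phi_*,0)$ on $\mathbb S^3$. All sufficiently small perturbations of these data, in a Sobolev space of high order, have causally geodesically complete developments. Conclusion (4) of Theorem \ref{t:main} holds in both time directions.
\end{corollary}

\begin{remark}[The threshold]
On de Sitter space, the physical gradient of a long-wavelength mode behaves like $e^{(z-1)s}$, with $z$ as in \eqref{e:roots}. The value $z=1$ corresponds to $-V''=4h^2$. This value is known in physics as the point where stationary thick walls cease to exist \cite{BV,BCG}. The last inequality in \eqref{e:hat} holds for all $V_1>0$ as soon as $\upsilon\ge\sqrt3$, which is about $0.35$ Planck masses. The numerical threshold found in \cite{SSTM} for $V_1=0$ is about $0.33$ Planck masses.
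\end{remark}

\begin{remark}[What is not proved]
We need $\min V>0$, although the minimum may be arbitrarily small, and $\ep_0$ depends on it. When \ref{A2} fails, we prove only that the decay estimate fails, and we make no claim about completeness. We also make no claim about the regularity of $\mathcal W$.
\end{remark}

\subsection{Related works}
For a cosmological constant, the no-hair property was proved by Wald \cite{Wald} in the homogeneous case and by Friedrich \cite{Friedrich} near de Sitter space. The formulation along individual observers follows Andr\'easson and Ringstr\"om \cite{AR}. Rendall \cite{Rendall04} treated potentials with a positive lower bound for homogeneous solutions.

The closest result is \cite{Ringstrom08}. It is local in space, so it applies to regions that have already fallen close to a nondegenerate minimum. A neighbourhood of a defect is never such a region. Later results without symmetry concern the stability of a homogeneous attractor, for instance for exponential potentials \cite{Ringstrom09,Bernhardt} or a massless field \cite{Fournodavlos}. For large data with two-dimensional symmetry orbits, see \cite{CHSV,WS}.

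A related loss of uniformity at future infinity occurs for fluids with sound speed above that of radiation. It was proved in symmetry on a fixed background by Oliynyk \cite{Oliynyk24}; see \cite{Marshall} for recent work with gravity. The idea that each point follows its own homogeneous solution, with the number of e-folds as time, is the separate universe approximation \cite{SB,SS}. Estimate \eqref{e:est2} justifies it for all times.

\subsection{Overviews, ideas and outlines}
\subsubsection{The tools taken from \cite{Liu}}
Liu \cite{Liu} compares solutions of a quasilinear wave equation with a reference ODE that blows up. Different points reach the singularity at different times. To synchronize them, he keeps the spatial coordinates and defines a new time by an ODE along each line $x=\text{const}$, whose right-hand side contains the unknown. The Jacobian of this change becomes an additional unknown. The resulting Fuchsian system, in the sense of \cite{Oliynyk16}, has a singular term of the wrong sign, which he handles with zoom-in coordinates and rescaled variables. We use both devices, with future infinity in place of the blowup time.

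\subsubsection{Overview of the method}\leavevmode

\underline{Difficulty 1: Different points expand at different rates.} In proper time, gradients grow at a rate set by the top of the potential, while the expansion that must compensate them is slowest at the bottom. The clock \eqref{e:clock} removes this mismatch. In the time $s$, every point expands like $e^s$, up to a bounded factor. We do not impose a new gauge on the Einstein equations. As in \cite{Liu}, we only re-slice, and we add the tilt $w_a=e_as$ to the unknowns. Since $h$ depends only on $\phi$, the equation for $w$ loses no derivative.

\underline{Difficulty 2: There is no single reference solution.} We need a bound for the linearization of \eqref{e:ode} along every orbit. The total dissipation is bounded, so each orbit spends only a bounded time away from the equilibria. The growth rate is therefore determined by \eqref{e:roots}.

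\underline{Difficulty 3: The singular term has the wrong sign, and it is large.} We zoom in on the comoving scale $\lambda\sim e^{-\mu s}$. This scale is smaller than the width of a defect and much larger than the horizon $\ep e^{-s}$. Such a scale exists because $\mu_*<1$. On it the solution is almost constant, so the energies grow at a rate independent of the number of derivatives. Interpolation then shows that the loss is negligible at low order. This last scheme is due to Rodnianski and Speck \cite{RS}; see also \cite{FRS}.

\subsubsection{Outline}
In \S\ref{s:2} we study the time transformation and the reference ODE. In \S\ref{s:3} we derive the symmetric hyperbolic system, and in \S\ref{s:4} we estimate it in the zoom-in variables. The theorems are proved in \S\ref{s:5}. Appendix \ref{s:data} constructs data, and Appendix \ref{s:tools} lists the standard results that we use.

\subsection{Notations}\label{s:not}
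Latin indices run from $1$ to $3$ and are summed when repeated. We write $X^I=X_{i_1}\cdots X_{i_p}$ and $|I|=p$. The fields $X_i$ are tangent to the slices $s=\text{const}$ and commute with $\partial_s$. Barred curvature tensors are those of the level sets of $T$. We put $h_0:=\min h>0$.

The constants $c_*,C_*,C_0,C_1,\beta_0$ depend only on $\Sigma$, the frame $X$, $V$, $\Theta$ and $\mu$. The constant $C_N$ may also depend on $N$. A plain $C$ or $c$ may depend on all parameters except $\ep$, and is uniform in $(s,x)$.

\section{The time transformation and analysis of the reference equation}\label{s:2}

\subsection{The time transformation}
We call a smooth solution on $[0,S)\times\Sigma$ or $[0,S]\times\Sigma$ \emph{adapted} if it induces the data at $s=0$, its coordinates are those of \S\ref{s:main}, and $|w|<h$. Since $g^{-1}(ds,ds)=|w|^2-h^2$, the slices are then compact and spacelike, and they are Cauchy hypersurfaces. An adapted solution exists for some $S>0$, by \ref{S1} and the existence of Gaussian coordinates near the initial slice.

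\begin{lemma}\label{l:clock}
An adapted solution satisfies
\begin{gather}
h\partial_sE_a^i=-k_{ab}E_b^i,\qquad h\partial_sw_a=\nabla h\cdot\psi_a-k_{ab}w_b,\label{e:Ew}\\
\partial_sT=h^{-1},\qquad w_a=-hE_a^iX_iT,\qquad \psi_a=E_a^iX_i\phi+h^{-1}w_a\pi,\label{e:wpsi}\\
(\Gamma_{abc}-\Gamma_{bac})E_c^i=e_aE_b^i-e_bE_a^i+E_a^jE_b^l\,c_{jl}^i,\label{e:Gam}
\end{gather}
where $[X_j,X_l]=c^i_{jl}X_i$.
\end{lemma}
\begin{proof}
The frame is parallel along $e_0$, so $[e_0,e_a]=-k_{ab}e_b$. Apply this identity to functions of $x$ and to $s$ to get \eqref{e:Ew}. By the Gauss lemma $e_aT=0$, and \eqref{e:wpsi} follows from \eqref{e:frame}. Finally, \eqref{e:Gam} is the $X_i$-component of $[e_a,e_b]=(\Gamma_{abc}-\Gamma_{bac})e_c$.
\end{proof}

\subsection{Approximate solutions of the reference equation}
Put
\[
\dd(Z)^2:=|\pi|^2+|\nabla V(\phi)|^2+|k-hI|^2,\qquad \mathcal E:=\{Z\in\K:\dd(Z)=0\}.
\]
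Then $\mathcal E$ is a compact set of the equilibria described in \S\ref{s:ref}, and $|F|\le C_0\dd$ on $\K$.

\begin{lemma}\label{l:ode}
There are $\beta_0,c_*,C_*>0$ with the following property. Let $Z:[0,s_1)\to\K$ be a $C^1$ curve with $0<\theta(0)\le\Theta$ and
\[
|\partial_sZ-F(Z)|+|r(Z)|\le\beta e^{-\delta s},\qquad \beta\le\beta_0 .
\]
Then the following hold for $0\le s\le s'<s_1$.
\begin{enumerate}[leftmargin=*]
\item We have $\theta\ge c_*$ and
\begin{equation}\label{e:mono}
\theta(s')\le\theta(s)+C_*\beta e^{-\delta s},\qquad V(\phi(s'))\le\tfrac13\theta(s)^2+C_*\beta e^{-\delta s}.
\end{equation}
Moreover $V(\phi)\le\frac12\Theta^2$ and $|\pi|^2+|k|^2\le\frac32\Theta^2$.
\item We have $|\sigma|\le C_*e^{-c_*s}$ and $\int_0^{s_1}(\dd^2+|k-hI|)\,ds\le C_*$.
\item The propagator $\Phi$ of the linear equation $\partial_s\xi=F'(Z(s))\xi$ satisfies $|\Phi(s',s)|\le C_*e^{\mu(s'-s)}$.
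\end{enumerate}
\end{lemma}
\begin{proof}
All constants in this proof depend only on $V$, $\Theta$ and $\mu$.

(1) By \eqref{e:r}, $\theta^2\ge3\min V-\frac32\beta$. Hence $\theta$ never vanishes, and $\theta\ge c_*$. The trace of the equation for $k$, combined with \eqref{e:r}, gives
\[
h\partial_s\theta=3V-\theta^2+O(\beta e^{-\delta s})=-\tfrac32\bigl(|\sigma|^2+|\pi|^2\bigr)+O(\beta e^{-\delta s}).
\]
Integration yields the first inequality in \eqref{e:mono}, and also
\begin{equation}\label{e:diss}
\int_0^{s_1}\bigl(|\sigma|^2+|\pi|^2\bigr)\,ds\le C .
\end{equation}
By \eqref{e:r} we have $V\le\frac13\theta^2+|r|$ and $|\pi|^2+|k|^2\le\theta^2+|r|$. The remaining claims follow when $\beta_0$ is small.

(2) The trace-free part of the equation for $k$ is $h\partial_s\sigma=-\theta\sigma+O(\beta e^{-\delta s})$. Since $\theta/h$ is bounded below, $\sigma$ decays exponentially. Next, $\theta^2-9h^2=\frac32(|\sigma|^2+|\pi|^2-r)$, so $|\theta-3h|$ is integrable by \eqref{e:diss}. This bounds the integrals of $|k-hI|$ and of its square. Finally,
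\begin{align*}
\partial_s(\pi\cdot\nabla V)&=h^{-1}\bigl(-|\nabla V|^2-\theta\,\pi\cdot\nabla V+\Hess V(\pi,\pi)\bigr)+O(\beta e^{-\delta s})\\
&\le-\frac{|\nabla V|^2}{2h}+C|\pi|^2+C\beta e^{-\delta s}.
\end{align*}
The function $\pi\cdot\nabla V$ is bounded, so \eqref{e:diss} bounds $\int|\nabla V|^2ds$.

(3) The matrices $F'(Z_*)$, $Z_*\in\mathcal E$, form a compact family with spectrum in $\{\operatorname{Re}z\le\mu_*\}$. Write their exponentials as Cauchy integrals over one contour in $\{\operatorname{Re}z<\mu\}$. This shows that there is $L>0$ with
\[
|e^{LF'(Z_*)}|\le\tfrac12e^{\mu L}\qquad\text{for all }Z_*\in\mathcal E .
\]
By continuous dependence there is $\kappa_1>0$ such that, if $Z$ stays within $\kappa_1$ of one point of $\mathcal E$ on an interval of length $L$, then the propagator across this interval has norm at most $e^{\mu L}$.

Call an interval of length $L$ \emph{good} if the integral of $\dd^2$ over it is at most $\kappa_2$. On a good interval, $\dd^2\le\kappa_2/L$ at some time, and the oscillation of $Z$ is at most $C_0(L\kappa_2)^{1/2}+\beta/\delta$. Since $\K$ is compact, we can choose $\kappa_2$ and $\beta_0$ so small that $Z$ stays within $\kappa_1$ of one point of $\mathcal E$ on every good interval.

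Now divide $[s,s']$ into intervals of length $L$ and one shorter interval. By (2), at most $C/\kappa_2+1$ of these fail to be good. Across each of those, the propagator is bounded by $\exp(L\sup_\K|F'|)$. Multiplying the bounds proves (3).
\end{proof}

\section{The symmetric hyperbolic formulation}\label{s:3}

\subsection{Derivation}
An adapted solution satisfies the standard equations
\begin{align}
e_0k_{ab}&=-\theta k_{ab}+V\delta_{ab}-\overline{\Ric}_{ab}+\psi_a\cdot\psi_b,\label{e:k}\\
e_0\Gamma_{abc}&=-k_{ad}\Gamma_{dbc}+\bar\nabla_bk_{ac}-\bar\nabla_ck_{ab},\label{e:G}\\
e_0\pi&=-\theta\pi-\nabla V+e_a\psi_a-\Gamma_{aab}\psi_b,\qquad e_0\psi_a=e_a\pi-k_{ab}\psi_b,\label{e:pi}
\end{align}
and the constraints \eqref{Eq2} hold on the level sets of $T$. Equation \eqref{e:k} comes from the Gauss equation. Equation \eqref{e:G} is the Codazzi equation, because the curvature component $g(R(e_0,e_a)e_b,e_c)$ equals $e_0\Gamma_{abc}+k_{ad}\Gamma_{dbc}$. With $v_b:=\Gamma_{cbc}$,
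\begin{equation}\label{e:ric}
\overline{\Ric}_{ab}=e_c\Gamma_{(ab)c}-e_{(a}v_{b)}+(\text{terms quadratic in }\Gamma).
\end{equation}
Adding the constraints makes this system symmetric. A system of this kind was found in vacuum by Fournodavlos and Smulevici \cite{FS}.

\begin{lemma}\label{l:sym}
Let $Y:=(k,\Gamma,\pi,\psi)$, with the inner product whose quadratic form is $|k|^2+\frac12|\Gamma|^2+|\pi|^2+|\psi|^2$. There are constant symmetric matrices $A^a$ and a smooth map $G$ such that every adapted solution satisfies $e_0Y=A^ae_aY+G(Y,\phi)$. Equivalently,
\begin{equation}\label{e:Y}
(h-w_aA^a)\partial_sY=A^aE_a^iX_iY+G(Y,\phi).
\end{equation}
\end{lemma}
\begin{proof}
Write $\simeq$ for equality up to smooth functions of $(Y,\phi)$. By \eqref{e:ric}, $\bar R\simeq-2e_cv_c$. The constraints therefore give
\[
e_cv_c\simeq0,\qquad P_b:=e_dk_{db}-e_b\theta\simeq0 .
\]
We may thus write \eqref{e:k} and \eqref{e:G} as
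\begin{align*}
e_0k_{ab}&\simeq-e_c\Gamma_{(ab)c}+e_{(a}v_{b)}-\delta_{ab}e_cv_c,\\
e_0\Gamma_{abc}&\simeq e_bk_{ac}-e_ck_{ab}+\delta_{ac}P_b-\delta_{ab}P_c .
\end{align*}
Together with \eqref{e:pi}, these equations define $A^a$. Since $\Gamma_{abc}=-\Gamma_{acb}$, we find
\begin{align*}
\langle Y',\xi_aA^aY\rangle={}&-\xi_c\bigl(k'_{ab}\Gamma_{abc}+k_{ab}\Gamma'_{abc}\bigr)+\xi_a\bigl(k'_{ab}v_b+k_{ab}v'_b\bigr)\\
&-\xi_a\bigl(\theta'v_a+\theta v'_a\bigr)+\xi_a\bigl(\pi'\cdot\psi_a+\pi\cdot\psi'_a\bigr).
\end{align*}
This is symmetric in $Y$ and $Y'$. Equation \eqref{e:Y} follows from \eqref{e:frame}.
\end{proof}

\subsection{Continuation}
We use \eqref{e:Y} only to estimate solutions of \eqref{Eq1} that are already known to exist. We therefore do not need to propagate the constraints.

\begin{lemma}\label{l:cont}
Consider an adapted solution on $[0,s_1)\times\Sigma$, with $s_1<\infty$. Suppose that $(Y,\phi,w,E)$ extends smoothly to $[0,s_1]\times\Sigma$, with $|w|<h$. Then the solution extends as an adapted solution beyond $s_1$.
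\end{lemma}
\begin{proof}
The matrix $E$ solves a linear ODE, so it is invertible at $s_1$. The frame \eqref{e:frame} therefore defines a smooth solution of \eqref{Eq1} on $[0,s_1]\times\Sigma$, whose last slice is spacelike. Solve \eqref{Eq1} with the data induced on this slice. By uniqueness, the new solution agrees with the old one just to the past of the slice, so the two can be glued. Now continue the geodesics, the parallel frame and $s$ by their ODEs. The geodesics are transverse to the compact slice, so $(s,x)$ remain coordinates for a short time, and $|w|<h$ persists.
\end{proof}

\section{Fuchsian formulation in zoom-in variables}\label{s:4}

\subsection{The zoom-in variables}
For a constant $\lambda_0\in(0,1]$ to be chosen, put
\[
\lambda:=\lambda_0e^{-\mu s},\qquad D_i:=\lambda X_i,\qquad \tE:=E/\lambda,\qquad W:=(\Gamma,\psi,w,\tE),\qquad U:=(Z,W).
\]
Equations \eqref{e:Y}, \eqref{e:Ew} and $h\partial_s\phi=\pi$ take the form
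\begin{equation}\label{e:U}
B^0(U)\partial_sU=B^i(U)D_iU+B(U).
\end{equation}
In the ordering $(Y;\phi,w,\tE)$, the matrices are
\[
B^0=\diag(h-w_aA^a;\,h,h,h),\qquad B^i=\diag(A^a\tE_a^i;\,0,0,0).
\]
The coefficients are smooth and do not depend on $\lambda_0$ or $\ep$. In the compactified time $\tau=-e^{-s}\in[-1,0)$ we have $\partial_s=-\tau\partial_\tau$, so \eqref{e:U} is a Fuchsian system.

Fix $w_0\in(0,\min\{1,h_0/2\}]$ so small that $B^0\ge h_0/2$ when $|W|\le w_0$. Throughout this section $\ep^{1/2}\le w_0$, and we consider an adapted solution on $[0,s_1)\times\Sigma$ that satisfies the bootstrap assumptions
\begin{equation}\label{e:boot}
Z\in\K,\qquad |W|\le\ep^{1/2}e^{-\delta s},\qquad |DU|\le\eta .
\end{equation}
Here $\eta\in(0,1]$. The parameters will be chosen in the order $N$, $\eta$, $\lambda_0$, $\ep_0$, and we require $\lambda_0\le\eta$.

\subsection{The energy estimate}
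Define
\[
\mathbb E_N(s):=\sum_{1\le|I|\le N}\int_\Sigma\langle D^IU,B^0D^IU\rangle .
\]

\begin{lemma}\label{l:energy}
For every $N\ge1$ we have $\partial_s\mathbb E_N\le(C_0+C_N\eta)\mathbb E_N$, where $C_0$ does not depend on $N$.
\end{lemma}
\begin{proof}
Write \eqref{e:U} as $\partial_sU=\mathcal A^i(U)D_iU+\mathcal B(U)$. Since $\partial_s\lambda=-\mu\lambda$, applying $D^I$ gives
\begin{equation}\label{e:comm}
\partial_sD^IU=\mathcal A^iD_iD^IU+\bigl(\mathcal B'(U)-\mu|I|\bigr)D^IU+\mathcal A^i[D^I,D_i]U+Q_I .
\end{equation}
The remainder $Q_I$ is a sum of smooth functions of $U$ multiplied by products $D^{I_1}U\cdots D^{I_p}U$, where
\[
p\ge2,\qquad |I_j|\ge1,\qquad \textstyle\sum_j|I_j|\le|I|+1 .
\]
Put $q:=\sum_j|I_j|-p$, so that $q+1\le N$. We apply \eqref{e:moser} to $f=XU$ and use $\lambda\le1$:
\[
\|D^{I_1}U\cdots D^{I_p}U\|_{L^2}\le C_N\|DU\|_{L^\infty}^{p-1}\,\lambda^{q+1}\|XU\|_{H^q}\le C_N\eta\,\mathbb E_N^{1/2}.
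\]
The commutator $[D^I,D_i]$ is a sum of terms $\lambda^{|I|+1-|J|}c_{IJ}(x)D^J$ with $1\le|J|\le|I|$. Its contribution is therefore bounded in $L^2$ by $C_N\lambda_0\mathbb E_N^{1/2}$, and $\lambda_0\le\eta$.

Pair \eqref{e:comm} with $2B^0D^IU$, and integrate the principal term by parts using the symmetry of $B^i$. The term with $-\mu|I|$ has a favourable sign. The remaining coefficients are
\[
\partial_sB^0,\qquad D_iB^i,\qquad \lambda(\operatorname{div}X_i)B^i,\qquad B^0\mathcal B'(U).
\]
They are bounded independently of $I$ and $N$, because $U$ lies in a fixed compact set and $|DU|\le1$. Summing over $I$ proves the lemma.
\end{proof}

Put $C_1:=(C_0+1)/2$. We now fix $N\ge3$ so large that
\begin{equation}\label{e:N}
\frac{2}{N-3/2}\Bigl(C_1+\frac32\Bigr)\le\frac\delta4,
\end{equation}
and then we fix $\eta$ with $C_N\eta\le1$.

At $s=0$ we have $w=0$. Definition \ref{d:data}, \eqref{e:wpsi} and \eqref{e:Gam} then give
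\begin{equation}\label{e:init}
\|W(0)\|_{H^N}\le C\ep,\qquad \mathbb E_N(0)\le C .
\end{equation}
Here we used that $\Gamma_{abc}$ is a linear combination of the quantities $\Gamma_{abc}-\Gamma_{bac}$, by the Koszul formula. Lemma \ref{l:energy} yields
\begin{equation}\label{e:top}
\mathbb E_N(s)^{1/2}\le Ce^{C_1s}.
\end{equation}

\subsection{The error in the reference equation}
Put $\mathcal R:=\partial_sZ-F(Z)$.

\begin{lemma}\label{l:err}
We have
\[
|e_aY|+|\mathcal R|+|r(Z)|\le C|W|,\qquad |DW|+|D\mathcal R|\le C\ep^{1/4}e^{-\delta s/2}.
\]
\end{lemma}
\begin{proof}
Let $f$ be a component of $Y$ or $W$. By \eqref{e:top}, $\|f\|_{H^N}\le C\lambda^{-N}e^{C_1s}$. Let $|J|\in\{1,2\}$ and $\vartheta=|J|/(N-\frac32)$. Then \eqref{e:N} implies $\vartheta\le\frac14$, and \eqref{e:GN} gives
\[
\|D^Jf\|_{L^\infty}\le C\|f\|_{L^\infty}^{1-\vartheta}\bigl(\lambda^{-3/2}e^{C_1s}\bigr)^\vartheta\le C\|f\|_{L^\infty}^{1-\vartheta}e^{\delta s/4}.
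\]
By \eqref{e:boot} we obtain
\begin{equation}\label{e:interp}
|DW|\le C\ep^{1/4}e^{-\delta s/2},\qquad |D^2Y|\le Ce^{\delta s/4}.
\end{equation}

Next, $e_aY=\tE_a^iD_iY+w_a\partial_sY$. We substitute \eqref{e:Y} for $\partial_sY$ and find
\[
e_aY=\mathcal S_a^i(U)D_iY+\mathcal S_a(U),
\]
where $\mathcal S_a^i$ and $\mathcal S_a$ are smooth and vanish when $W=0$. Hence
\[
|e_aY|\le C|W|,\qquad |D(e_aY)|\le C\bigl(|W|+|DW|+|W|\,|D^2Y|\bigr).
\]
By \eqref{e:k}, \eqref{e:pi} and the first constraint,
\[
\mathcal R=h^{-1}\bigl(0,\ e_a\psi_a-\Gamma_{aab}\psi_b,\ \psi_a\cdot\psi_b-\overline{\Ric}_{ab}\bigr),\qquad r(Z)=\bar R-|\psi|^2 .
\]
In view of \eqref{e:ric}, each term here is linear in $e_aY$ or quadratic in $(\Gamma,\psi)$. The lemma follows from \eqref{e:boot} and \eqref{e:interp}.
\end{proof}

\subsection{Improvement of the bootstrap assumptions}

\begin{proposition}\label{p:imp}
If $\lambda_0$ and then $\ep_0$ are chosen small enough, the following hold on $[0,s_1)\times\Sigma$. The estimates \eqref{e:est1} are valid, $Z$ stays in a fixed compact subset of the interior of $\K$, and
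\begin{equation}\label{e:imp}
|W|\le C\ep e^{-\delta s}\le\tfrac12\ep^{1/2}e^{-\delta s},\qquad |DU|\le\tfrac12\eta .
\end{equation}
\end{proposition}
\begin{proof}
By Lemma \ref{l:err}, each curve $s\mapsto Z(s,x)$ satisfies the hypotheses of Lemma \ref{l:ode} with $\beta=C\ep^{1/2}$. Part (1) of that lemma gives the claim about $\K$.

\underline{(a) The gradient of $Z$.} We have $\partial_sX_iZ=F'(Z)X_iZ+X_i\mathcal R$. Since $\lambda(s')e^{\mu(s'-s)}=\lambda(s)$, Duhamel's formula and Lemma \ref{l:ode}(3) give
\[
|DZ(s)|\le C_*\Bigl(\lambda_0|XZ(0)|+\int_0^s|D\mathcal R|\,ds'\Bigr)\le C_*\lambda_0\|XZ(0)\|_{L^\infty}+C\ep^{1/4}.
\]
By the Sobolev inequality, $\|XZ(0)\|_{L^\infty}$ is bounded in terms of $M$. The constant $C_*\geq1$ does not depend on $\lambda_0$. We can therefore fix $\lambda_0\le\eta$ so that the first term on the right is at most $\eta/4$. With the bound for $DW$ in Lemma \ref{l:err}, we get $|DU|\le\eta/2$ for small $\ep$. In particular $|XZ|\le Ce^{\mu s}$.

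\underline{(b) The frame.} By \eqref{e:Ew},
\[
\partial_s(e^sE)=-h^{-1}(k-hI)\,e^sE .
\]
The coefficient is integrable by Lemma \ref{l:ode}(2), so the propagator of this equation and its inverse are bounded. This proves the bounds for $E$ and $E^{-1}$ in \eqref{e:est1}, and it gives $|\tE|\le C\ep e^{-\delta s}$. Now apply $X_i$ to the equation. The new source term is $-X_i(k/h)\,e^sE=O(\ep e^{\mu s})$. Since $\mu>0$, we conclude that $|XE|\le C\ep e^{-\delta s}$.

\underline{(c) The remaining variables.} From $\partial_sT=h^{-1}$ and (a) we obtain
\begin{equation}\label{e:XT}
|XT|\le Ce^{\mu s}.
\end{equation}
Then \eqref{e:wpsi} gives $|w|+|\psi|\le C\ep e^{-\delta s}$. We have $|e_aE|\le C|E|(|XE|+|w|)$, so \eqref{e:Gam} and the Koszul formula give
\[
|\Gamma|\le C|E^{-1}|\,|E|\,\bigl(|XE|+|w|+|E|\bigr)\le C\ep e^{-\delta s}.
\]
This proves \eqref{e:imp} for small $\ep$.
\end{proof}

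\section{Proofs of the main theorems}\label{s:5}

\subsection{The proof of Theorem \ref{t:main}}

\subsubsection{Step 1: Global existence}
At $s=0$ we have $|W|+|DW|+|r|\le C\ep$ by \eqref{e:init}, and $|DZ|\le\eta/4$ by the choice of $\lambda_0$. By \eqref{e:r} and $\theta\le\Theta$, $Z(0)$ lies in the interior of $\K$. So \eqref{e:boot} holds strictly at $s=0$.

Let $s_1>0$ be the supremum of those $S$ for which an adapted solution satisfying \eqref{e:boot} exists on $[0,S]\times\Sigma$. Suppose that $s_1<\infty$. Lemma \ref{l:energy} holds at every order, so all spatial derivatives of $U$ are bounded on $[0,s_1)$. By \eqref{e:U}, the same is true of all mixed derivatives, and $U$ extends smoothly to $s_1$. Lemma \ref{l:cont} extends the solution beyond $s_1$. By Proposition \ref{p:imp}, \eqref{e:boot} continues to hold for a short time, which is a contradiction.

Hence $s_1=\infty$. Proposition \ref{p:imp} and Lemma \ref{l:err} prove (2). They also show that Lemma \ref{l:ode} applies with $\beta=C\ep$.

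\subsubsection{Step 2: Geodesic completeness}
Let $u=u^0e_0+u^ae_a$ be future directed and causal, so that $\sum_a(u^a)^2\le(u^0)^2$. Since $|w|\le h_0/2$, the quantity $u(s)=hu^0+w_au^a$ is comparable to $u^0$. Every causal curve can thus be parametrized by $s$, and
\begin{equation}\label{e:speed}
|dx/ds|\le C|E|\le C\ep e^{-s}.
\end{equation}
In particular $s\to\infty$ along every future inextendible causal curve.

Along a causal geodesic with affine parameter $\varsigma$, Lemma \ref{l:ode} gives
\[
\frac{du^0}{d\varsigma}=-k_{ab}u^au^b\le|\sigma|(u^0)^2\le C_*e^{-c_*s}(u^0)^2,
\]
where we used $\theta>0$. Thus $\frac{d}{ds}\log u^0\le Ce^{-c_*s}$, and $u^0$ is bounded. It follows that $ds/d\varsigma$ is bounded, so $\varsigma\to\infty$.

Our solution is a development of the data, so it embeds in the maximal one. Every point to the future of $\Sigma$ in the maximal development lies on a timelike geodesic starting from $\Sigma$. By completeness, this geodesic never leaves $[0,\infty)\times\Sigma$. This proves (1).

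\subsubsection{Step 3: Asymptotics}
Fix $x$. The function $\dd^2$ is integrable in $s$ and has bounded derivative, so it tends to zero. By \eqref{e:mono} and $\theta\ge c_*$, the function $\theta$ has a positive limit $3H(x)$. This proves (3).

By \eqref{e:speed}, a future inextendible causal curve $\mathfrak c$ has a limiting position $x_{\mathfrak c}$. Moreover, every $(s,y)\in J^-(\mathfrak c)$ with $s\geq0$ satisfies $\operatorname{dist}(y,x_{\mathfrak c})\le C\ep e^{-s}$. By \eqref{e:est1},
\[
|Z(s,y)-Z(s,x_{\mathfrak c})|\le C\ep e^{-\delta s}.
\]
Write $H=H(x_{\mathfrak c})$. Then $k\to HI$, $\pi\to0$ and $V\to3H^2$, uniformly on $J^-(\mathfrak c)$. Also $\psi$, $\Gamma$ and $e_aY$ tend to zero uniformly, and hence so do $\bar\nabla k$ and the curvature of the level sets of $T$.

By the Gauss and Codazzi equations, the components $R_{abcd}$ and $R_{0abc}$ converge to their values for constant curvature $H^2$. The components $R_{0a0b}$ are linear combinations of $R_{abcd}$ and $\Ric_{ab}$, and $\Ric_{ab}\to3H^2\delta_{ab}$. They therefore converge to the same de Sitter values. This proves (4).

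\subsubsection{Step 4: Volumes}
By \eqref{e:frame}, the metric induced on a slice $s=\text{const}$ has components
\[
g(X_i,X_j)=(E^{-1})_i^a(E^{-1})_j^a-X_iT\,X_jT .
\]
By \eqref{e:est1} and \eqref{e:XT}, this matrix is at least $c\,\ep^{-2}e^{2s}I$ when $\ep$ is small. The set in (5) contains the ball of radius $c\rho e^{-\mu s}$ about $x$ in $\Sigma$. This proves (5). \qed

\subsection{The proof of Theorem \ref{t:top}}
(1) By \eqref{e:mono}, for all $y\in\Sigma$ and $s'\ge s$,
\begin{equation}\label{e:trap}
V(\phi(s',y))\le\tfrac13\theta(s,y)^2+C\ep e^{-\delta s}.
\end{equation}
Take $s=0$ and $C\ep\le\kappa/2$. Then $V(\phi)\le c-\kappa/2$ on $\iota(\partial B)$ at all times, so $3H^2<c$ there.

Suppose that $3H(x)^2<c$. Then the right-hand side of \eqref{e:trap} is less than $c$ at $y=x$ for some $s=s_x$. By continuity the same holds for $y$ in a neighbourhood of $x$. On this neighbourhood, $V(\phi)<c$ for all $s'\ge s_x$, and $3H^2<c$. In particular $\{3H^2<c\}$ is open.

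If this set contained the compact set $\iota(B)$, then $\phi(S,\cdot)\circ\iota$ would map $B$ into $\{V<c\}$ for some $S$. The maps $\phi(s,\cdot)\circ\iota|_{\partial B}$, $0\le s\le S$, form a homotopy in $\{V<c\}$. The initial map would then be null-homotopic, contrary to our assumption.

(2) The critical points of \eqref{e:hat} are the minima $|\phi|=\upsilon$ and the origin, where $\Hess V=-a\upsilon^2I$. So \ref{A1} and \ref{A2} hold. Take $c=V(0)$. The set $\{V<c\}=\{0<|\phi|<\sqrt2\upsilon\}$ retracts onto $\mathbb S^{m-1}$.

Choose a smooth $f:\Tbb^3\to\Rbb^m$ with a zero at which $df$ has rank $m$. Let $\iota$ be a small $m$-dimensional disc through this zero, transverse to $\ker df$. Then $f\ne0$ on $\iota(\partial B)$, and $f/|f|$ is not null-homotopic there. Take the data of Lemma \ref{l:data}, with $\phi_*=0$. For them $r=-|\psi|^2$, so \eqref{e:r} gives, on $\iota(\partial B)$,
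\[
\tfrac13\theta^2=V(\alpha f)+\tfrac12|\sigma|^2+\tfrac12|\psi|^2\le V(0)-c'\alpha^2+C(\alpha^4+\alpha^2\ep^2)
\]
for some $c'>0$. Fix $\alpha$ small and then $\ep$ small. We can arrange that all hypotheses of (1) hold with room to spare, so they also hold for nearby data.

The only critical values are $V_1$ and $V(0)$. Therefore $\mathcal W=\{3H^2\ge c\}$. By (1) and its proof, this set is closed and nonempty, and it misses $\iota(\partial B)$. On its complement $V(\phi)\to V_1$, that is, $|\phi|\to\upsilon$. For $m=1$, the field cannot vanish once it is trapped in $\{V<c\}$. So the sign of the limit is locally constant on the complement of $\mathcal W$, and it differs at the two points of $\iota(\partial B)$. \qed

\subsection{The proof of Theorem \ref{t:sharp}}
Let $\phi_*$ be a critical point at which $\Hess V$ has a unit eigenvector $n$ with eigenvalue $b\le-\frac43V(\phi_*)$. Then \eqref{e:roots} has a root $z\ge1$. Take the data \eqref{e:planar} with
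\[
\phi=\phi_*+n\sin x^1,\qquad k_2=h(\phi_*).
\]
We use the system \eqref{e:U} with $\lambda\equiv1$, that is, with $\mu=0$ and $\lambda_0=1$.

As $\ep\to0$, the data converge in every $H^N$ to data with $W=0$, $r=0$ and $\theta>0$. Along \eqref{e:ode} one computes $h\partial_sr=-2\theta r$, so $r$ stays zero. Then $\theta$ is positive and nonincreasing, and by \eqref{e:r} the orbits are global and bounded. These orbits, together with $W=0$, form a smooth solution $U^0$ of \eqref{e:U}.

By \ref{S3}, for small $\ep$ the system has a smooth solution $U^\ep$ on $[0,S]\times\Tbb^3$, and $U^\ep\to U^0$ in $C^1$. By uniqueness and Lemma \ref{l:cont}, the adapted solution exists on $[0,S]\times\Tbb^3$ and coincides with $U^\ep$.

At $x=0$, the limit $U^0$ sits at the equilibrium $(\phi_*,0,h(\phi_*)I)$. Hence $\ep^{-1}E\to e^{-s}I$ and $\pi\to0$ there, while $\ep^{-1}w$ stays bounded by \eqref{e:wpsi}. The derivative $X_1\phi^0(s,0)$ solves the linearized equation, with initial value $n$ and zero initial velocity. Therefore
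\[
X_1\phi^0(s,0)=\frac{(z+3)e^{zs}+ze^{-(z+3)s}}{2z+3}\,n .
\]
By \eqref{e:wpsi}, $\ep^{-1}|\psi_1(S,0)|\to e^{-S}|X_1\phi^0(S,0)|\ge\frac12e^{(z-1)S}\ge\frac12$. \qed

\subsection{The proof of Corollary \ref{c:dS}}
Put $H=h(\phi_*)$, and let $X_i$ be orthonormal for $g_{\mathbb S^3}$. On the slice $T=T_1$ of de Sitter space,
\[
E=\ep I,\qquad \ep=\frac{H}{\cosh(HT_1)},\qquad k=H\tanh(HT_1)\,I .
\]
These data lie in $\mathcal D(\ep;3H,M,N)$ with $M$ independent of $T_1$. Fix $T_1$ so large that $\ep$ is below the threshold of Theorem \ref{t:main} for the parameters $4H$ and $M+1$. By Cauchy stability, the development of any sufficiently small perturbation contains a Cauchy hypersurface with data in $\mathcal D(\ep;4H,M+1,N)$. Theorem \ref{t:main} applies to its future. The same argument works with time reversed. \qed

\appendix

\section{Construction of initial data}\label{s:data}
Let $\Sigma=\Tbb^3$, $X_i=\partial_i$, $\gamma=\ep^{-2}\delta_{ij}$, $e_a=\ep\partial_a$ and $\pi=0$. The constraints become
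\begin{equation}\label{e:flat}
\theta^2-|k|^2=2V(\phi)+\ep^2|\partial\phi|^2,\qquad \partial_ak_{ab}=\partial_b\theta .
\end{equation}

\subsection{Data of large amplitude}
For any smooth $\phi=\phi(x^1)$ and any constant $k_2>0$, a solution of \eqref{e:flat} is
\begin{equation}\label{e:planar}
k=\diag(k_1,k_2,k_2),\qquad k_1=\frac{2V(\phi)+\ep^2|\partial_1\phi|^2-2k_2^2}{4k_2}.
\end{equation}
Here $\theta=(2V+\ep^2|\partial_1\phi|^2+6k_2^2)/(4k_2)>0$, and all norms in Definition \ref{d:data} are bounded uniformly in $\ep$.

\subsection{Data without symmetry}
\begin{lemma}\label{l:data}
Let $\phi_*$ be a critical point of $V$, let $f:\Tbb^3\to\Rbb^m$ be smooth, and let $N\ge3$. For all small $\alpha>0$ and all $\ep\in(0,1]$, there is a smooth solution of \eqref{e:flat} with
\[
\phi=\phi_*+\alpha f,\qquad \|k-h(\phi_*)I\|_{H^N}\le C\alpha^2,
\]
where $C$ does not depend on $\alpha$ or $\ep$.
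\end{lemma}
\begin{proof}
We look for $k_{ab}=\ell\delta_{ab}+\partial_a\partial_bu$, with $\ell\in\Rbb$ and $u\in H^{N+2}$ of mean zero. The second equation in \eqref{e:flat} then holds identically. The right-hand side of the first equation is $6h(\phi_*)^2+O(\alpha^2)$ in $H^N$. At $(\ell,u)=(h(\phi_*),0)$, the left-hand side equals $6h(\phi_*)^2$, and its derivative is
\[
(\dot\ell,\dot u)\mapsto4h(\phi_*)(3\dot\ell+\Delta\dot u).
\]
This is an isomorphism onto $H^N$, so the inverse function theorem gives the solution and the bound. The equation for $u$ is elliptic because $\theta I-k>0$, and so $u$ is smooth.
\end{proof}

\section{Standard results}\label{s:tools}
\begin{enumerate}[leftmargin=*,label=(S\arabic*)]
\item\label{S1} Smooth data satisfying \eqref{Eq2} have a smooth globally hyperbolic development. It is locally unique up to isometry, and every development embeds in a unique maximal one. Cauchy stability holds: given a compact slab in a development, data that are close in a Sobolev space of high order have developments that are close on this slab in any prescribed $C^l$ norm. See \cite{CBG} and \cite{RingstromBook}. The number of scalar fields plays no role in the proofs.

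\item\label{S2} On a closed three-manifold, the Moser and Gagliardo--Nirenberg inequalities \cite[Ch.~13, \S3]{Taylor}, \cite{Nirenberg} read
\begin{gather}
\|X^{J_1}f\cdots X^{J_p}f\|_{L^2}\le C\|f\|_{L^\infty}^{p-1}\|f\|_{H^q},\qquad q=\textstyle\sum_j|J_j|,\label{e:moser}\\
\|X^Jf\|_{L^\infty}\le C\|f\|_{L^\infty}^{1-\vartheta}\|f\|_{H^N}^{\vartheta},\qquad \vartheta=\frac{|J|}{N-3/2}\in(0,1).\label{e:GN}
\end{gather}
In \eqref{e:moser} the factors may be different components of a vector-valued $f$.

\item\label{S3} Suppose that a quasilinear symmetric hyperbolic system with smooth coefficients has a smooth solution on $[0,S]\times\Tbb^3$. Then smooth data that are sufficiently close in $H^4$ give unique smooth solutions on $[0,S]\times\Tbb^3$, and these depend continuously on the data in $C([0,S];H^4)$ \cite{Kato}.
\end{enumerate}

\end{document}
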